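\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{On soliton resolution for the Degasperis--Procesi and Novikov equations without weights or spectral assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution for the Cauchy problem
\begin{align*}
&m_t+u^\sigma m_x+3u^{\sigma-1}u_xm=0,\qquad m=u-u_{xx},\\
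&m(x,0)=m_0(x)>0,\qquad m_0-1\in H^1(\R),
\end{align*}
which is the Degasperis--Procesi equation for $\sigma=1$ and the Novikov equation for $\sigma=2$. Nothing else is assumed about the size, the decay or the spectrum of the data. As $t\to\infty$, the solution approaches, uniformly on the line, a finite or infinite train of smooth solitons with distinct speeds. There is exactly one soliton for each zero of a scattering coefficient of $m_0$. On rays outside the radiation zone $5/8\le x/t\le4$ the convergence of $m$ holds in $H^1$. The asymptotic stability of smooth $N$-solitons follows for both equations. The proof uses a positivity property of the $3\times3$ Lax pair to show that all limits of the solution along space-time translations are reflectionless.
\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of Gardner, Greene, Kruskal and Miura \cite{GGKM}, the inverse scattering transform has been the main evidence for the soliton resolution conjecture. The conjecture says that a global solution of a dispersive equation eventually separates into solitons and decaying radiation. The steepest descent method of Deift and Zhou \cite{DZ} for Riemann--Hilbert (RH) problems, and its $\bar\partial$ version due to McLaughlin and Miller \cite{MM}, have made this precise for many integrable equations; see for instance \cite{BJM}.

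For the modified Camassa--Holm (mCH) equation this was done by Yang and Fan \cite{YF}, whose paper is our starting point. They describe the solution in each solitonic region of the $(x,t)$-plane, with explicit error terms. Their data lie in a weighted Sobolev space and are generic: there are no spectral singularities and only finitely many eigenvalues, all simple. Hypotheses of this kind are needed to set up and deform the RH problem, but they are not part of the conjecture.

Our purpose is to remove such hypotheses for the two classical equations of Camassa--Holm type with $3\times3$ Lax pairs. They can be written together as
\begin{equation}\label{eq}
m_t+u^\sigma m_x+3u^{\sigma-1}u_xm=0,\qquad m=u-u_{xx},\qquad u\to1\ \text{ as }|x|\to\infty .
\end{equation}
For $\sigma=1$ this is the Degasperis--Procesi (DP) equation \cite{DP,DHH}, a model for shallow water waves \cite{CL}. The substitution $u=1+\tilde u(x-t,t)$ turns it into the DP equation with linear dispersion on the zero background. For $\sigma=2$ it is the Novikov equation \cite{Nov,HW}, which like the mCH equation has a cubic nonlinearity. Any other positive background reduces to $1$ by scaling.

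The inverse scattering theory of \eqref{eq} was developed in \cite{CIL,BS,BSZ}, for positive $m$ tending rapidly to its background. Long-time asymptotics with solitons were obtained for generic, rapidly decaying data by Yang and Fan \cite{YFN} for the Novikov equation and by Zhou, Wang and Fan \cite{ZWF} for the DP equation. In unweighted spaces the known results are local. Smooth solitons are orbitally stable \cite{LLW,EJL}, and peakons on the zero background are asymptotically stable \cite{Mol,Pal}. For the Camassa--Holm equation, asymptotic stability of smooth solitons was proved recently in \cite{CLLW}. Resolution without genericity is known for some equations with a self-adjoint spectral theory, such as the dispersionless Camassa--Holm equation \cite{ET} and the Benjamin--Ono equation \cite{GGM}. We know of no such result for \eqref{eq}.

We assume only that $m_0>0$ and $m_0-1\in H^1(\R)$. For such data the usual Jost functions need not exist, and we do not exclude infinitely many eigenvalues. Let $m_c(x-ct)$, $c>4$, denote the smooth solitons. We show (Theorem \ref{main} in Section \ref{s8}) that $m_0$ determines speeds $c_1>c_2>\dots>4$ and positions $x_j(t)=c_jt+O(t^{1/2})$ such that
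\begin{equation}
m(x,t)=1+\sum_{j\le n(t)}\bigl(m_{c_j}(x-x_j(t))-1\bigr)+o(1),\qquad t\to\infty,
\end{equation}
uniformly in $x\in\R$. Here $n(t)$ tends to the number of eigenvalues. On rays with $x/t>4$ or $x/t<5/8$ we also get convergence in $H^1$. Unlike the RH method, our argument gives no rate of convergence and no formula for the radiation.

The strategy is to classify the limits of $m(x_n+\cdot,t_n)$. That such limits should be reflectionless is suggested by Remling's theorem \cite{Rem} on spatial translates of Jacobi matrices, which builds on work of Breimesser and Pearson \cite{BP}. Their proof needs a self-adjoint second-order problem, and transfer matrices that preserve a half-plane for complex values of the spectral parameter. Our problem has order three, and no such half-plane is available in the time direction. We replace self-adjointness by an invariant cone. This is a form of the total positivity of the cubic string, which was used for peakons in \cite{LS,HLS}. We replace the half-plane property by a maximum principle and an analytic continuation in the initial condition. We also adapt the semicontinuity argument of Deift and Killip \cite{DK} and the monotonicity argument of Martel, Merle and Tsai \cite{MMT}.

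The rest of the paper is organized in the order of the proof. Section \ref{s2} constructs renormalized Jost functions. Section \ref{s3} introduces the cone and describes the discrete spectrum. Section \ref{s4} reduces the problem near the continuous spectrum to order two, and Section \ref{s5} proves that limit profiles are reflectionless. Section \ref{s6} shows that each limit profile is constant or a single soliton. Section \ref{s7} contains the energy estimates, and Section \ref{s8} gives the main theorem.

\section{The Lax pair and its spectral analysis}\label{s2}

\subsection{Notation}

Vectors are columns, and $y\cdot z=y^Tz$ is bilinear. We write $\eta=\im\lambda$ and
\[
\lambda_0=\frac{2}{3\sqrt3},\qquad \D=\C\setminus(-\infty,-\lambda_0],\qquad \Omega=\C\setminus(-\infty,0].
\]
The \emph{cut} is the open half-line $(-\infty,-\lambda_0)$. Let
\[
\M_R=\{m:\ R^{-1}\le m\le R,\ \|m-1\|_{H^1}\le R\},\qquad \M=\bigcup_{R>1}\M_R .
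\]
Each $\M_R$ is translation invariant and compact for locally uniform convergence. To $m\in\M$ we attach
\[
u=\tfrac12e^{-|x|}*m,\qquad \rho=m^{\sigma/3},\qquad \dot m=-u^\sigma m_x-3u^{\sigma-1}u_xm .
\]
Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $R$.

We use three standard facts of function theory.
\begin{itemize}
\item[(F1)] Let $F$ be holomorphic in $|\lambda-\xi|<2r$, $\xi\in\R$, with $|F|\le|\eta|^{-p}$. Then $|F|\le C_pr^{-p}$ for $|\lambda-\xi|\le r$, because $|F|^{1/(2p)}$ is subharmonic. Hence, if $|F|\lesssim(1+|\lambda|)^{p'}|\eta|^{-p}$ near an isolated singularity in $\R\cup\{\infty\}$, that singularity is at most a pole.
\item[(F2)] If uniformly bounded holomorphic functions in a triangle converge pointwise, then their boundary values converge weak-$*$ in $L^\infty$.
\item[(F3)] Let $\mathcal H$ be the class of functions holomorphic in $\Omega$, positive on $(0,\infty)$, and mapping $\C^+$ into $\C^+$. For $F\in\mathcal H$, the function $\log(F/F(1))$ is bounded on each compact subset of $\Omega$, and
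\[
|F(\pm ir)|\asymp F(r)\quad(r>0),\qquad |F(\lambda)/F(1)|^{\pm1}\lesssim(1+|\lambda|^2)/|\eta| .
\]
All constants are independent of $F$. This follows from the Schwarz--Pick lemma for $\log F$ and the Herglotz representations of $F$ and $-1/F$.
\end{itemize}

\subsection{Global solutions and solitons}

Equation \eqref{eq} is a transport equation for $m-1$ whose velocity is two derivatives smoother than the unknown. The usual local theory applies \cite{Yin,HH}, and the constant background changes nothing in it. For $m_0\in\M$ it gives a unique solution with $m-1\in C_tH^1\cap C^1_tL^2$, on a time interval depending only on $\|m_0-1\|_{H^1}$. This solution is a limit of smooth solutions, and it stays positive along characteristics.

We need two conservation laws:
\begin{equation}\label{cons}
\rho_t+(u^\sigma\rho)_x=0,\qquad \mathfrak e_t+(u^\sigma\mathfrak e-\Gamma)_x=0,\qquad \mathfrak e=\frac{(\rho-1)^2}{\rho}+\frac{m_x^2}{9m^2\rho},
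\end{equation}
where
\begin{equation}\label{Gamma}
\Gamma=\begin{cases}2(u-m)(\rho^{-1}-1)+3\rho^2-2m-1,&\sigma=1,\\
(u_x^2+u^2-um)\rho^{-1}+3um^{1/3}-2u^2-1,&\sigma=2.\end{cases}
\end{equation}
The first is immediate. For the second, both $\mathfrak e_t+(u^\sigma\mathfrak e)_x$ and $\Gamma_x$ equal
\[
2(u^\sigma)_x(\rho^{-1}-1)+2\sigma^{-2}(u^\sigma)_{xx}(\rho^{-1})_x .
\]
So the energy $H[m]=\int\mathfrak e\,dx$ is conserved.

\begin{Proposition}\label{global}
For $m_0\in\M$ the solution is global, and there is $R$ with $m(\cdot,t)\in\M_R$ for all $t$.
\end{Proposition}
\begin{proof}
The arithmetic-geometric mean inequality gives $\mathfrak e\ge|(\log\rho+\rho^{-1})_x|$. Hence
\begin{equation}\label{coer}
\sup_x(\log\rho+\rho^{-1}-1)\le H[m].
\end{equation}
Thus $m$ is bounded above and below, and then $H[m]\asymp\|m-1\|_{H^1}^2$.
\end{proof}

\begin{lemma}\label{sol}
Let $c>4$. Apart from $m\equiv1$, the solutions $m\in\M$ of $\dot m+cm_x=0$ are the translates of one even function $m_c=u_c-u_c''$, which is strictly decreasing for $x>0$.
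\end{lemma}
\begin{proof}
The equation is equivalent to $(c-u^\sigma)\rho=c-1$. So $0<u<c^{1/\sigma}$ and
\[
u''=F(u):=u-\Bigl(\frac{c-1}{c-u^\sigma}\Bigr)^{3/\sigma},\qquad (u')^2=2\int_1^uF .
\]
The function $F$ is strictly concave, $F(1)=0$ and $F'(1)=(c-4)/(c-1)>0$. Also $\int_1^uF\to-\infty$ as $u^\sigma\to c$. Therefore $\int_1^uF$ is positive for $u<1$ and has exactly one zero for $u>1$, which is simple. There is thus exactly one homoclinic orbit.
\end{proof}

\subsection{The Lax pair and the phase functions}

After a change of basis, the Lax pairs of \cite{DHH,HW} take the common form
\begin{equation}\label{lax}
\Psi_x=U\Psi,\qquad\Psi_t=V\Psi,
\end{equation}
\[
U=\begin{pmatrix}1&\alpha&0\\0&0&\alpha\\\lambda\beta&0&-1\end{pmatrix},\qquad
V=-u^\sigma U+\begin{pmatrix}r&0&0\\s&0&0\\0&s&-r\end{pmatrix}+\frac1\lambda\begin{pmatrix}1&g&g^2\\0&0&-g\\0&0&1\end{pmatrix},
\]
where
\[
(\alpha,\beta,r,s,g)=\begin{cases}(1,\ m,\ u_x,\ u-u_x,\ 1),&\sigma=1,\\(m,\ 1,\ -uu_x,\ u,\ u+u_x),&\sigma=2.\end{cases}
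\]
Write $U=U_\infty+(m-1)U_1$. In terms of matrix units, $U_1=\lambda E_{31}$ for $\sigma=1$ and $U_1=E_{12}+E_{23}$ for $\sigma=2$. Let $J=E_{13}-E_{22}+E_{31}$. A direct computation gives, for every $m\in\M$,
\begin{gather}
V_x-[U,V]=\dot m\,U_1,\qquad \operatorname{tr}U=0,\qquad\operatorname{tr}V=2/\lambda,\label{zc}\\
JU(-\lambda)J=-U(\lambda)^T,\qquad JV(-\lambda)J=-V(\lambda)^T.\label{sym}
\end{gather}
Along a solution of \eqref{eq}, the system \eqref{lax} therefore has a fundamental matrix $T(x,t,\lambda)$ with $T(0,0,\lambda)=I$. It is holomorphic for $\lambda\neq0$ and real for real $\lambda$. We also use the adjoint system $\Phi_x=-U^T\Phi$, $\Phi_t=-V^T\Phi$.

The eigenvalues of $U_\infty$ are the roots of $k^3-k=\lambda$. The right and left eigenvectors are
\[
e^-(k)=(1,\,k-1,\,k(k-1))^T,\qquad e^+(k)=(k(k+1),\,k+1,\,1)^T .
\]
With $V_\infty$ the value of $V$ for $m\equiv1$, we have
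\begin{equation}\label{evec}
e^+\cdot e^-=3k^2-1,\qquad e^+\cdot U_1e^-=\sigma\lambda,\qquad V_\infty e^-=(k^2/\lambda-k)e^- .
\end{equation}
Let $k(\lambda)$ be the root with $k(0)=1$. It maps $\D$ conformally onto the region $\re k>0$, $3(\re k)^2-(\im k)^2>1$, and $\im k$ has the sign of $\eta$. For $\lambda\in\D\cap(-\D)$ put
\[
k_3=k(\lambda),\qquad k_1=-k(-\lambda),\qquad k_2=-k_1-k_3,\qquad \kappa=k_3-k_2 .
\]
Then $\kappa^2=4-3k_1^2$, and the same identity holds for the other pairs of roots. So two roots have equal real parts only if $\lambda$ is real and $|\lambda|\ge\lambda_0$. It follows that for $\lambda\in\D$ the gap $\gamma(\lambda)$ between $\re k(\lambda)$ and the real parts of the other two roots is positive.

Across the cut, $k_1$ is holomorphic and $k_3$ continues into $k_2$. On the cut $k_2=\bar k_3$, so $\kappa$ is imaginary, and $\kappa'\ne0$. Hence $\gamma\asymp|\eta|$ near compact subsets of the cut.

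By \eqref{cons} we may define $N(x,t)$ by
\[
N_x=\rho-1,\qquad N_t=1-u^\sigma\rho,\qquad N(0,0)=0 .
\]
Both derivatives are bounded in $L^2_x$, uniformly in $t$. Hence
\begin{equation}\label{N}
|N(x,t)-N(x',t)|\lesssim|x-x'|^{1/2},\qquad|N(x,t)|\lesssim(|x|+|t|)^{1/2}.
\end{equation}
For the second bound, note that $\|N(\cdot,t)-N(\cdot,0)\|_{L^2}\lesssim|t|$. So $|N(x',t)-N(x',0)|\lesssim|t|^{1/2}$ for some $x'\in[0,|t|]$.

The phase functions are
\begin{equation}\label{theta}
\theta_j=k_jx+\Bigl(\frac{k_j^2}{\lambda}-k_j\Bigr)t+\frac{3\lambda}{3k_j^2-1}N(x,t),\qquad j=1,2,3 .
\end{equation}
They satisfy $\theta_1+\theta_2+\theta_3=2t/\lambda$ and $\theta_1(\lambda)=-\theta_3(-\lambda)$, and
\begin{equation}\label{diff}
\theta_3-\theta_2=\kappa(\lambda)\bigl(x-c(\lambda)t+b(\lambda)N\bigr),\qquad c(\lambda)=1+\frac1{k(-\lambda)^2-1}.
\end{equation}
The functions $b$ and $c$ are holomorphic near $(-\infty,0)\setminus\{-\lambda_0\}$ and real on this set. On $(-\lambda_0,0)$ the function $c$ increases from $4$ to $\infty$. For a single potential $m\in\M$ we use the same formulas with $t=0$.

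\subsection{Renormalized Jost functions}

\begin{Proposition}\label{jost}
Let $m\in\M_R$ and $\lambda\in\D$. The $x$-equation and its adjoint have unique solutions
\[
\Psi=f^-e^{\theta_3},\qquad\Phi=f^+e^{-\theta_3},\qquad f^\pm(x,\lambda)\to e^\pm(k_3)\quad(x\to\pm\infty).
\]
The vectors $f^\pm(x,\lambda)$ are holomorphic in $\lambda$ and depend continuously on $m-1\in H^1$. On bounded subsets of $\D$ at a positive distance from $-\lambda_0$,
\begin{equation}\label{upper}
|f^\pm(x,\lambda)|\le\exp\bigl(C\gamma(\lambda)^{-2}\bigr),\qquad x\in\R .
\end{equation}
For $\lambda>0$ all components of $f^\pm$ are positive, and $|f^\pm(x,1)|\asymp1$.
\end{Proposition}
\begin{proof}
We treat $f^-$; for $f^+$ one reverses $x$. We use a truncated Harris--Lutz transformation \cite{HL}. Let $k=k_3$, $P=e^-(e^+)^T/(3k^2-1)$ and $P'=I-P$. Choose a Hermitian norm in which $P$ is orthogonal and
\[
\re\langle(U_\infty-k)y,y\rangle\le-\tfrac12\gamma|y|^2\qquad\text{for }y=P'y .
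\]
This norm can be taken uniformly equivalent to the Euclidean one. Indeed, we can diagonalize $U_\infty$ away from $\lambda=\lambda_0$, and near $\lambda_0$ the gap is bounded below.

Let $Q$ be the block off-diagonal $L^2$ solution of
\[
Q_x=[U_\infty,Q]+(m-1)(PU_1P'+P'U_1P).
\]
It is the convolution of $m-1$ with a kernel of size $O(e^{-\gamma|x|/2})$. So $\|Q\|_{L^2}\lesssim\gamma^{-1}$, and $Q\to0$ at infinity. Put $\tilde Q=\chi(|Q|/\varepsilon_0)Q$, where $\varepsilon_0$ is a small constant and $\chi$ is a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. By \eqref{evec} and $3(\rho-1)=\sigma(m-1)+O(|m-1|^2)$, the substitution $\Psi=e^{\theta_3}(I+\tilde Q)Y$ gives
\[
Y_x=(A+B)Y,\qquad A=P'\bigl(U_\infty-k+O(|m-1|)\bigr)P',\qquad|B|\lesssim|m-1|^2+|Q|^2 .
\]
Where $|Q|\le\varepsilon_0/2$, the bound on $B$ comes from the equation for $Q$. Elsewhere it holds because $B$ is bounded. Moreover,
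\[
\re\langle AY,Y\rangle\le\bigl(-\tfrac12\gamma+C|m-1|\bigr)|P'Y|^2\lesssim\gamma^{-1}|m-1|^2|Y|^2 .
\]
So the propagator $\mathcal G(x,y)$ of $A$ is bounded for $x\ge y$, and every solution satisfies $|Y(x)|\le\exp(C\gamma^{-2})|Y(y)|$ for $x\ge y$. Since $B\in L^1$, the Volterra equation
\[
Y(x)=e^-+\int_{-\infty}^x\mathcal G(x,y)B(y)Y(y)\,dy
\]
has a bounded solution. This gives existence, uniqueness and \eqref{upper}. Near $x=-\infty$ the cutoff is inactive, so there the solution is holomorphic in $\lambda$ and continuous in $m$. These properties extend to all $x$ through the differential equation.

For $\lambda>0$ the vector $e^-$ is positive and the off-diagonal entries of $U$ are nonnegative. Hence $f^-$ is positive. At $\lambda=1$, positivity and the smallness of $\varepsilon_0$ give $e^+\cdot Y\asymp|Y|$. Since $e^+\cdot AY=0$, we get $|\partial_x\log(e^+\cdot Y)|\lesssim|B|$. Thus $|f^-(x,1)|\asymp1$.
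\end{proof}

Define the scattering coefficient and a rank-one projection by
\begin{equation}\label{aPi}
a(\lambda)=\Phi\cdot\Psi=f^+\cdot f^-,\qquad\Pi(x,\lambda)=\frac{\Psi\Phi^T}{a(\lambda)} .
\end{equation}
The function $a$ is independent of $x$ and holomorphic in $\D$. At $\lambda=0$ we have $\Psi=e^x(1,0,0)^T$ and the first component of $\Phi$ is $2e^{-x}$, so $a(0)=2$. The projection satisfies $\Pi_x=[U,\Pi]$.

Now let $m$ solve \eqref{eq}. For fixed $t$ and $x\to\pm\infty$, we have $T(x,t)T(x,0)^{-1}\to e^{tV_\infty}$ and $N(x,t)-N(x,0)\to0$. By \eqref{evec} and uniqueness, $\Psi$ and $\Phi$, formed at each time with the phase \eqref{theta}, also solve their $t$-equations. In particular \emph{$a$ does not depend on $t$}.

The symmetry \eqref{sym} gives further solutions:
\begin{equation}\label{others}
\Psi^{(1)}=J\Phi(-\lambda),\qquad\Phi^{(1)}=J\Psi(-\lambda),\qquad\Psi^{(2)}=e^{2t/\lambda}\,\Phi^{(1)}\times\Phi .
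\end{equation}
Here $\Psi^{(1)}$ and $\Psi^{(2)}$ solve \eqref{lax}, and $\Phi^{(1)}$ solves the adjoint system. We have
\begin{equation}\label{orth}
\Phi^{(1)}\cdot\Psi=0,\qquad\Phi\cdot\Psi^{(1)}=0,\qquad\Phi^{(1)}\cdot\Psi^{(1)}=a(-\lambda).
\end{equation}
The first two products vanish because they are constant and tend to $0$ at one end of the line. Consequently, where $a(\lambda)a(-\lambda)\ne0$, the matrices
\[
\Pi_3=\Pi,\qquad\Pi_1(\lambda)=J\Pi(-\lambda)^TJ,\qquad\Pi_2=I-\Pi_1-\Pi_3
\]
are the projections onto $\Psi$, $\Psi^{(1)}$, $\Psi^{(2)}$ respectively, each along the other two vectors.

\section{Positivity and the discrete spectrum}\label{s3}

\subsection{An invariant cone}

Write $\psi_j$ and $\phi_j$ for the components of $\Psi$ and $\Phi$, and put
\[
w^-=\Psi/\psi_1,\qquad w^+=\Phi/\phi_3,\qquad d=w^+\cdot w^-,\qquad\text{so that}\quad\Pi=w^-(w^+)^T/d .
\]

\begin{Proposition}\label{cone}
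Let $m\in\M_R$.
\begin{itemize}
\item[(a)] For $\lambda\in\Omega$, no component of $\Psi$ or $\Phi$ vanishes, and $a(\lambda)\neq0$. The functions $w_2^-,w_3^-,w_1^+,w_2^+$ and $d^{1/2}$ belong to $\mathcal H$. In $\C^+$ the three products $\phi_j\psi_j$ have continuous arguments whose pairwise differences lie in $(-\pi,\pi)$.
\item[(b)] For $\lambda\ge1$ we have $w_j^-\asymp\lambda^{(j-1)/3}$, $w^+_j\asymp\lambda^{(3-j)/3}$ and $d\asymp\lambda^{2/3}$.
\item[(c)] If $m_n\to m$ locally uniformly within $\M_R$, then $w^\pm$, $d$ and $\Pi$ converge for each $x$, locally uniformly in $\lambda\in\Omega$.
\end{itemize}
\end{Proposition}
\begin{proof}
(a) By Proposition \ref{jost} and complex conjugation, it suffices to consider $\eta>0$. Let $\mathcal C$ be the open set of vectors with nonzero components for which the angles
\[
\delta_1=\arg\frac{\psi_2}{\psi_1},\qquad\delta_2=\arg\frac{\psi_3}{\psi_2},\qquad\delta_3=\arg\frac{\lambda\psi_1}{\psi_3}
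\]
lie in $(0,\pi)$ and have sum $\arg\lambda$. For $e^-$ the three ratios are $k-1$, $k$ and $k+1$, so $e^-\in\mathcal C$. Thus $\Psi\in\mathcal C$ near $x=-\infty$. The $x$-equation gives
\begin{align*}
(\partial_x-1)\im(\psi_2\bar\psi_1)&=\alpha\im(\psi_3\bar\psi_1),\\
(\partial_x+1)\im(\psi_3\bar\psi_2)&=\beta\im(\lambda\psi_1\bar\psi_2),\\
\partial_x\im(\lambda\psi_1\bar\psi_3)&=\alpha\im(\lambda\psi_2\bar\psi_3).
\end{align*}
In $\mathcal C$ the right sides are positive, since the sum of any two angles lies in $(0,\pi)$. So none of the three imaginary parts on the left can reach $0$, and $\Psi\in\mathcal C$ for all $x$.

In the variable $-x$, the vector $(\phi_3,\phi_2,\phi_1)$ solves the same system with the signs on the diagonal reversed. The same argument shows that it lies in $\mathcal C$, with angles $\delta_j'$. The products $w_j^+w_j^-$, $j=1,2,3$, have arguments
\[
\delta_1'+\delta_2',\qquad\delta_1'+\delta_1,\qquad\delta_1+\delta_2 .
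\]
These lie in $(0,2\pi)$ and differ pairwise by less than $\pi$. Hence $d\ne0$ and $0<\arg d<2\pi$. This proves (a).

(b) Let $\lambda=z^3\ge1$. Use the unknowns $z^{1-j}\psi_j$ and the variable $zx$. The system then has diagonal $(1/z,0,-1/z)$ and cyclic entries $\alpha,\alpha,\beta$. All entries of its transfer matrix over a unit interval are therefore $\asymp1$. So the components of a solution that is positive on the whole line are comparable. The same holds for $\Phi$.

(c) Let $1\le\lambda\le2$. By Birkhoff's theorem \cite{Bir}, matrices with entries $\asymp1$ are uniform strict contractions of the positive cone in the projective metric. So the direction of $\Psi(x)$ is within $Ce^{-l/C}$ of that of the solution equal to $(1,1,1)^T$ at $x-l$. The latter depends continuously on $m|_{[x-l,x]}$. The same holds for $\Phi$. This proves convergence on $[1,2]$, and (F3) with Vitali's theorem extends it to $\Omega$.
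\end{proof}

\begin{corollary}\label{bounds}
Uniformly in $x$ and $m\in\M_R$,
\begin{equation}\label{Pibd}
|\Pi|\lesssim\Bigl(\frac{1+|\lambda|^2}{|\eta|}\Bigr)^4,\qquad|\Pi_{jl}(x,\pm ir)|\lesssim r^{(j-l)/3}\quad(r\ge1),
\end{equation}
where $\Pi_{jl}$ are the entries of $\Pi$. The functions $\log|f_1^-|$ and $\log|f^+_3|$ are $O(1)$ on compact subsets of $\Omega$, and $O(|\eta|^{-3})$ near compact subsets of the cut.
\end{corollary}
\begin{proof}
The bounds \eqref{Pibd} follow from (F3). The function $\log|f_1^-|$ is harmonic in $\Omega$, bounded above by \eqref{upper}, and bounded below at $\lambda=1$. Harnack's inequality bounds it on compact subsets of $\Omega$. For $\lambda=\xi+i\eta$ with $\eta>0$ small, apply Harnack's inequality in the disc with center $\xi+i$ and radius $1-\eta/2$, where the upper bound is $C\eta^{-2}$. The function $f_3^+$ is treated in the same way.
\end{proof}

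\subsection{The order of the poles}

\begin{lemma}\label{order}
Let $m\in\M$ and $\xi<0$. Suppose that, for $\lambda\in\C^+$ near $\xi$, the matrix $\Pi(0,\lambda)$ is given by a meromorphic function of $(\lambda-\xi)^{1/2}$. Then $\Pi(0,\lambda)=O(|\lambda-\xi|^{-1})$.
\end{lemma}
\begin{proof}
Since $\Pi$ has rank one, we can rescale $\Psi$ and $\Phi$ so that they are holomorphic in $(\lambda-\xi)^{1/2}$ and nonzero at $\xi$. Then $\Phi\cdot\Psi\sim C(\lambda-\xi)^p$ with $C\ne0$, and we must show that $p\le1$.

The system is cyclic and $\xi\ne0$. So no component of a nonzero solution vanishes on an interval. Choose $x$ at which all six components are nonzero for $\lambda=\xi$. At this $x$, the three arguments in Proposition \ref{cone}(a) converge as $\lambda\to\xi$. The argument of $\Phi\cdot\Psi$ lies between the least and the greatest of them. It therefore varies by at most $\pi+o(1)$ on small half-circles about $\xi$. Thus $p\le1$.
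\end{proof}

Proposition \ref{cone}, Lemma \ref{order} and $a(0)=2$ give the following description of the discrete spectrum.

\begin{corollary}\label{zeros}
The zeros of $a$ in $\D$ are simple and lie in $(-\lambda_0,0)$. They form a finite or infinite sequence $\lambda_1>\lambda_2>\cdots$, which can accumulate only at $-\lambda_0$.
\end{corollary}

From now on $m(x,t)$ is a fixed solution with $m_0\in\M$, and $\lambda_j$, $j\ge1$, are the zeros for $m_0$. We put $c_j=c(\lambda_j)$ and $\kappa_j=\kappa(\lambda_j)>0$. Then $c_1>c_2>\dots>4$, and the $c_j$ can accumulate only at $4$.

\subsection{Localization of the residues}

\begin{Proposition}\label{loc}
Let $\mathcal R_j(x,t)=\res_{\lambda=\lambda_j}\Pi(x,t,\lambda)$. There is $y_j(t)=c_jt+O(t^{1/2})$, defined for $t\ge1$, such that
\begin{equation}\label{resid}
|\mathcal R_j(x,t)|\le C_je^{-\kappa_j|x-y_j(t)|/2},\qquad\int_\R\beta\,(\mathcal R_j)_{13}\,dx=1 .
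\end{equation}
Moreover $y_j(t+s)-y_j(t)$ is bounded when $s$ is bounded.
\end{Proposition}
\begin{proof}
Let $\lambda=\lambda_j$. By \eqref{orth} and $a(-\lambda_j)\ne0$, the vectors $\Phi^{(1)}$ and $\Phi$ are independent, and both annihilate $\Psi$. So $\Psi$ is a multiple of $\Psi^{(2)}$, with a factor independent of $(x,t)$. In the same way, $\Phi$ is a constant multiple of $e^{-2t/\lambda}\Psi^{(1)}\times\Psi$. By \eqref{upper},
\begin{equation}\label{two}
|\Psi|\le C_j\min(e^{\theta_3},e^{\theta_2}),\qquad|\Phi|\le C_j\min(e^{-\theta_3},e^{-\theta_2}).
\end{equation}
Hence $\mathcal R_j=\Psi\Phi^T/a'(\lambda_j)=O(e^{-|\theta_3-\theta_2|})$.

Let $y_j(t)$ be a zero of $x\mapsto\theta_3-\theta_2$. By \eqref{N} and \eqref{diff}, such a zero exists, it equals $c_jt+O(t^{1/2})$, and
\[
|\theta_3-\theta_2|\ge\tfrac12\kappa_j|x-y_j(t)|-C_j .
\]
This gives the first part of \eqref{resid}. Since $N_t$ is bounded, it also gives the last assertion.

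Finally,
\[
(\Phi\cdot\partial_\lambda\Psi)_x=\beta\phi_3\psi_1=-(\partial_\lambda\Phi\cdot\Psi)_x .
\]
By \eqref{two} and Cauchy's estimate for $f^\pm$, the product $\Phi\cdot\partial_\lambda\Psi$ tends to $0$ as $x\to-\infty$, and $\partial_\lambda\Phi\cdot\Psi$ tends to $0$ as $x\to+\infty$. Therefore $a'(\lambda_j)=\int\beta\phi_3\psi_1\,dx$.
\end{proof}

\section{The continuous spectrum}\label{s4}

\subsection{Reduction to order two}

Let $\mathcal I$ be a short closed interval centered at a point of the cut. Let $\T\subset\C^+$ be the open isosceles triangle with base $\mathcal I$ and base angles $\pi/8$, and let $\omega$ be its harmonic measure at a fixed interior point. Near a base vertex, the density of $\omega$ is of the order of the seventh power of the distance to that vertex. Hence
\begin{equation}\label{sides}
\int_{\partial\T\setminus\mathcal I}\eta^{-3}\,d\omega<\infty .
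\end{equation}

A tilde will denote evaluation at $-\lambda$. Near $\mathcal I$, the components of $\tilde w^\pm$ and the function $\tilde d$ are holomorphic with modulus $\asymp1$. On $\mathcal I$ they are positive. The plane
\[
\mathcal E=\{y:\Phi^{(1)}\cdot y=0\}=\{y:\ \tilde w_2^-y_2=\tilde w^-_3y_1+y_3\}
\]
is thus holomorphic across $\mathcal I$ and real on $\mathcal I$. It is transported by $T$, and it contains $\Psi$ and $\Psi^{(2)}$. On $\mathcal E$ we use the coordinates $(y_3+iy_1,\ y_3-iy_1)$, and in these coordinates we write
\begin{equation}\label{pq}
\Psi=F\,(1,p),\qquad\Psi^{(2)}=G\,(q,1).
\end{equation}
Thus $p=(w_3^--i)/(w_3^-+i)$. Put also $p^+=(w_1^+-i)/(w_1^++i)$. By Proposition \ref{cone}, $|p|<1$ and $|p^+|<1$ in $\T$.

\begin{lemma}\label{red}
If $\mathcal I$ is short enough, the following hold uniformly for potentials in $\M_R$. In $\T$ the function $q$ is holomorphic, $|q|\le2$, and
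\begin{equation}\label{FG}
\log|F|=\re\theta_3+O(\eta^{-3}),\qquad\log|G|=\re\theta_2+O(\eta^{-3}).
\end{equation}
Almost everywhere on $\mathcal I$ we have $|q|\le1$ and $1-|q|\asymp1-|p^+|$.
\end{lemma}
\begin{proof}
Let $z$ be the ratio of the third to the first component of $\Psi^{(2)}$, so that $q=(z+i)/(z-i)$. Let $\tau=\tilde w_2^-\tilde w_2^+$. In the relation $\Phi\cdot\Psi^{(2)}=0$, eliminate the middle components by means of $\Psi^{(2)}\in\mathcal E$ and $\Phi\cdot\Psi^{(1)}=0$. This gives
\[
(z+\tilde w_3^-+\tau)(w_1^++\tilde w_1^++\tau)=\tau\tilde d .
\]
For real $\lambda$, the resulting map $w_1^+\mapsto z$ sends the upper half-plane onto the lower one. So $p^+\mapsto q$ is then an automorphism of the unit disc, taken from a compact family. For $\lambda\in\T$ its coefficients change by $O(\eta)$. This proves the statements on $q$.

It follows that $|F|\asymp|\Psi|$ and $|G|\asymp|\Psi^{(2)}|$. The vector $\Phi$ annihilates $\Psi^{(1)}$, whereas $|\Phi^{(1)}\cdot\Psi^{(1)}|\asymp|\Phi^{(1)}||\Psi^{(1)}|$. Hence $|\Phi^{(1)}\times\Phi|\asymp|\Phi^{(1)}||\Phi|$. Now \eqref{FG} follows from \eqref{upper} and Corollary \ref{bounds}.
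\end{proof}

\subsection{Logarithmic integrability}

The next estimate takes the place of the usual bounds on the reflection coefficient. The subscript $0$ denotes the value at $(x,t)=(0,0)$.

\begin{Proposition}\label{szego}
We have
\[
\int_{\mathcal I}\log\frac1{(1-|p_0|)(1-|q_0|)}\,d\omega<\infty .
\]
\end{Proposition}
\begin{proof}
Suppose first that $m_0-1$ has compact support. Then $\Psi=e^-(k_3)e^{\theta_3}$ near $x=-\infty$, so $\Psi$ is continuous up to $\mathcal I$. For $\xi\in\mathcal I$, both $\Psi\times\bar\Psi$ and $\Phi^{(1)}$ solve the adjoint equation. Comparing them near $x=-\infty$ gives $\Psi\times\bar\Psi=C(\xi)\Phi^{(1)}$, where $C$ is continuous, nonzero and independent of the potential. Take second components at $x=0$ and use Corollary \ref{bounds} at $-\xi$. We obtain
\[
|F_0|^2(1-|p_0|^2)=4\im(\psi_3\bar\psi_1)\asymp1\qquad\text{on }\mathcal I .
\]
The function $\log|F_0|$ is harmonic in $\T$ and continuous on its closure. The mean value property, \eqref{sides} and \eqref{FG} show that $\int_{\mathcal I}\log|F_0|\,d\omega=O(1)$. Thus
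\begin{equation}\label{sz}
\int_{\mathcal I}-\log(1-|p_0|^2)\,d\omega\le C,
\end{equation}
where $C$ depends only on $R$ and $\mathcal I$.

A general $m_0$ is a locally uniform limit of such potentials within a fixed $\M_R$. By Proposition \ref{cone}(c) and (F2), the corresponding functions $p_0$ converge weakly on $\mathcal I$. The integrand in \eqref{sz} is a nonnegative convex function of $p_0$, so \eqref{sz} passes to the limit. The same argument, with $\Phi\times\bar\Phi$ and $\Psi^{(1)}$, gives \eqref{sz} for $p_0^+$. Lemma \ref{red} transfers it to $q_0$.
\end{proof}

\section{Limit profiles are reflectionless}\label{s5}

A \emph{limit profile} is a locally uniform limit
\begin{equation}\label{lim}
m_\infty=\lim_{n\to\infty}m(x_n+\cdot,t_n),\qquad t_n\to\infty,\quad x_n\in\R .
\end{equation}
It belongs to $\M_R$. Every sequence $(x_n,t_n)$ with $t_n\to\infty$ has a subsequence along which the limit exists. In this section the subscript $n$ denotes the value at $(x_n,t_n)$, and the subscript $\infty$ denotes the value for $m_\infty$ at $x=0$.

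\begin{Proposition}\label{refl}
For every limit profile, $p_\infty=\bar q_\infty$ almost everywhere on the cut.
\end{Proposition}
\begin{proof}
\emph{Step 1: the sign of the phase.} Let $l_n=|x_n|+t_n$. Passing to a subsequence, assume that $(x_n,t_n)/l_n\to(x_*,t_*)\neq(0,0)$. Continue $\kappa$ from $\C^+$ across the cut. By \eqref{N} and \eqref{diff},
\[
l_n^{-1}(\theta_3-\theta_2)(x_n,t_n,\lambda)\to\Theta(\lambda):=\kappa(\lambda)(x_*-c(\lambda)t_*)
\]
locally uniformly near the cut. The function $\Theta$ tends to $0$ at $-\lambda_0$ and is not identically zero. So $\Theta'$ has isolated zeros, and it suffices to work on a short interval $\mathcal I$ about a point where $\Theta'\ne0$. All the functions above are imaginary on $\mathcal I$. Hence, for one choice of sign and all large $n$,
\begin{equation}\label{sign}
\pm\re(\theta_3-\theta_2)(x_n,t_n,\lambda)\gtrsim l_n\eta,\qquad\lambda\in\overline{\T} .
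\end{equation}
We take the plus sign. For the minus sign, interchange $(F,p)$ with $(G,q)$, and interchange the two coordinates on $\mathcal E$.

\emph{Step 2: a bound independent of $n$.} Put
\[
S_n=\frac{G_n/G_0}{F_n/F_0}.
\]
By \eqref{FG} and \eqref{sign}, $S_n\to0$ pointwise in $\T$, and $\log|S_n|\le C\eta^{-3}$. Each individual $S_n$ is bounded in $\T$, because $T(x_n,t_n,\lambda)^{\pm1}$ is bounded there.

For $\lambda\in\mathcal I$, the matrix $T(x_n,t_n,\lambda)$ acts on the coordinates $(y_1,y_3)$ of $\mathcal E$ as a real $2\times2$ matrix. Its determinant is positive, by continuity in $(x,t)$, and it multiplies the form $\im(y_3\bar y_1)$ by this determinant. So it induces an automorphism $M_n=M_n(\lambda)$ of the unit disc. Almost everywhere on $\mathcal I$,
\[
p_n=M_n(p_0),\qquad\bar q_n=M_n(\bar q_0),\qquad|S_n|^2=\frac{1-|p_n|^2}{1-|q_n|^2}\cdot\frac{1-|q_0|^2}{1-|p_0|^2}.
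\]
Let $\delta$ be the distance from $p_0$ to $\bar q_0$ in the metric $2|dz|/(1-|z|^2)$. It is also the distance from $p_n$ to $\bar q_n$. Since $\log(1-|z|^2)$ is $1$-Lipschitz in this metric,
\[
|S_n|\le e^\delta\le\frac4{(1-|p_0|)(1-|q_0|)}\qquad\text{a.e. on }\mathcal I .
\]
By \eqref{sides} and Proposition \ref{szego}, the functions $\log|S_n|$ therefore have a common nonnegative $\omega$-integrable majorant on $\partial\T$. Let $h$ be a holomorphic function in $\T$ such that $-\log|h|$ is the Poisson integral of this majorant. Then $h$ is bounded, its boundary values are nonzero almost everywhere, and the maximum principle gives $|hS_n|\le1$ in $\T$. By (F2), for each $j\ge1$,
\begin{equation}\label{null}
(1-p_nq_n)\,q_n^{j-1}(hS_n)^j\rightharpoonup0\qquad\text{weak-$*$ in }L^\infty(\mathcal I).
\end{equation}

\emph{Step 3: continuation in the initial condition.} Fix $\varepsilon>0$ and a measurable set $A\subset\mathcal I$ on which $|p_0|,|q_0|\le1-\varepsilon$ and $|h|\ge\varepsilon$. For complex $\zeta$ with $\dist(\zeta,[0,1])<\varepsilon/2$, put
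\[
z_\zeta=p_0+\zeta(\bar q_0-p_0),\qquad L_n(\zeta)=\int_A\bigl(M_n(z_\zeta)-p_n\bigr)\,d\lambda .
\]
Since $|z_\zeta|<1$, the functions $L_n$ are holomorphic and uniformly bounded.

The vector $(1,z_\zeta)$ is proportional to $(1,p_0)+s(q_0,1)$, where $s=(z_\zeta-p_0)/(1-z_\zeta q_0)$. Its image under $T(x_n,t_n,\lambda)$ is proportional to $(1,p_n)+sS_n(q_n,1)$. If $|\zeta|<\varepsilon^2/4$, then $|s/h|\le\frac12$ on $A$, and
\[
M_n(z_\zeta)-p_n=\frac{(1-p_nq_n)sS_n}{1+sS_nq_n}=\sum_{j\ge1}\Bigl(\frac sh\Bigr)^j(1-p_nq_n)(-q_n)^{j-1}(hS_n)^j .
\]
The series converges uniformly in $n$, and $s/h$ does not depend on $n$. By \eqref{null}, $L_n(\zeta)\to0$ for these $\zeta$. Vitali's theorem then gives
\[
L_n(1)=\int_A(\bar q_n-p_n)\,d\lambda\to0 .
\]
On the other hand, $p_n\rightharpoonup p_\infty$ and $q_n\rightharpoonup q_\infty$ on $\mathcal I$, by Proposition \ref{cone}(c) and (F2). Hence $\int_A(\bar q_\infty-p_\infty)\,d\lambda=0$. Since $A$ and $\varepsilon$ are arbitrary, the result follows.
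\end{proof}

\begin{corollary}\label{cont}
For a limit profile, $\Pi_3$ continues holomorphically across the cut into $\Pi_2$, and $\Pi_2$ continues into $\Pi_3$.
\end{corollary}
\begin{proof}
It suffices to take $x=0$. Near each point of the cut, $p_\infty$ and $q_\infty$ are bounded in $\C^+$. By Proposition \ref{refl} and Morera's theorem, they extend to the lower side as $\overline{q_\infty(\bar\lambda)}$ and $\overline{p_\infty(\bar\lambda)}$ respectively. The system is real, so this says that the lines spanned by $\Psi$ and $\Psi^{(2)}$ continue into each other. The vector $\Psi^{(1)}$ is holomorphic across the cut. This gives a meromorphic continuation of the projections.

On $\mathcal E$ we have $\Pi_3=(1,p_\infty)^T(1,-q_\infty)/(1-p_\infty q_\infty)$. On the cut the denominator equals $1-|p_\infty|^2\ge0$, so any pole there has even order. Lemma \ref{order} excludes such poles.
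\end{proof}

\section{The asymptotic soliton profiles}\label{s6}

\subsection{Classification of the limit profiles}

\begin{lemma}\label{poles}
Let $m_\infty$ be given by \eqref{lim}. Its projection $\Pi$ is holomorphic in $\D$ except for at most simple poles at the points $\lambda_j$, with residues $\lim_n\mathcal R_j(x_n+x,t_n)$. There is a pole at $\lambda_j$ if and only if $x_n-y_j(t_n)$ is bounded. This happens for at most one $j$.
\end{lemma}
\begin{proof}
The functions $\Pi(x_n+x,t_n,\cdot)$ converge in $\Omega$ by Proposition \ref{cone}(c). By \eqref{Pibd} and (F1), they are uniformly bounded on compact subsets of $\D\setminus\{\lambda_1,\lambda_2,\dots\}$. So they converge there too. This gives the first assertion. The second follows from \eqref{resid} and dominated convergence. The last holds because the speeds $c_j$ are distinct.
\end{proof}

\begin{Proposition}\label{class}
If the projection of a limit profile $m_\infty$ has no pole, then $m_\infty\equiv1$. If it has a pole at $\lambda_j$, then $m_\infty$ is a translate of $m_{c_j}$.
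\end{Proposition}
\begin{proof}
In this proof all objects refer to $m_\infty$, which we denote by $m$. Take $c=c_j$ in the second case, and any real $c$ in the first. Put
\[
X(x,\lambda)=\sum_{l=1}^3h_l\Pi_l,\qquad h_l=(c-1)k_l+k_l^2/\lambda .
\]
Then $X_x=[U,X]$ and $X(\lambda)=-JX(-\lambda)^TJ$. We will show that $X=V+cU$.

\emph{Step 1: $X$ is a Laurent polynomial in $\lambda$.} By the symmetry, the only finite singularities to examine are on $(-\infty,0]$. At $0$ there is at most a simple pole. By Corollary \ref{cont}, $X$ is holomorphic across the cut. Next, write
\begin{equation}\label{X}
X=\kappa(\lambda)(c-c(\lambda))\Pi_3+h_2(I-\Pi_1)+h_1\Pi_1 .
\end{equation}
The factor $c-c(\lambda)$ cancels the possible pole at $\lambda_j$.

The point $-\lambda_0$ is now an isolated singularity. By \eqref{Pibd} and (F1) it is at most a pole. Then \eqref{X} shows that $\Pi_3$ is meromorphic in $(\lambda+\lambda_0)^{1/2}$. Lemma \ref{order} and $\kappa=O(|\lambda+\lambda_0|^{1/2})$ give $X=O(|\lambda+\lambda_0|^{-1/2})$. So this singularity is removable. Finally, \eqref{Pibd} and (F1) show that $X$ has at most a pole at infinity.

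\emph{Step 2: the degree of $X$.} Give the monomial $\lambda^nE_{il}$ the degree $3n+l-i$. This degree is additive under products. The second bound in \eqref{Pibd} holds for all three projections, and $h_l=O(|\lambda|^{1/3})$ for large $\lambda$. Hence $X$ contains only terms of degree at most $1$. The same is true of $V$. Also $U=D+\Lambda$, where
\[
D=\operatorname{diag}(1,0,-1),\qquad\Lambda=\alpha(E_{12}+E_{23})+\lambda\beta E_{31}
\]
have degrees $0$ and $1$.

\emph{Step 3: identification of $X$.} Let $Y=X-V-cU$. As $x\to\pm\infty$, Proposition \ref{cone}(c) shows that the $\Pi_l$ tend to the spectral projections of $U_\infty$, for nonreal $\lambda$. By \eqref{evec}, all coefficients of $Y$ then tend to $0$. By \eqref{zc},
\begin{equation}\label{Y}
Y_x-[D,Y]-[\Lambda,Y]=-(\dot m+cm_x)U_1 ,
\end{equation}
and the right side has degree $1$.

Suppose the lowest nonzero homogeneous part $Z$ of $Y$ has degree at most $0$. Then $Z_x=[D,Z]$, so each coefficient of $Z$ is a constant times an exponential. It tends to $0$ at both ends of the line, so $Z=0$, a contradiction. Thus $Y$ is homogeneous of degree $1$.

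The part of \eqref{Y} of degree $2$ is $[\Lambda,Y]=0$. This gives $Y=\varphi(x)\Lambda$ for a scalar function $\varphi$. For $\sigma=1$, the $(1,2)$ entry of \eqref{Y} reads $\varphi'=\varphi$. For $\sigma=2$, the $(3,1)$ entry reads $\varphi'=-2\varphi$. In both cases $\varphi=0$. Hence $Y=0$ and
\[
\dot m+cm_x=0 .
\]
In the first case this holds for all $c$, so $m\equiv1$. In the second case $m\not\equiv1$, since the constant potential has $a=3k^2-1\ne0$ in $\D$. Lemma \ref{sol} finishes the proof.
\end{proof}

\subsection{The positions of the solitons}

\begin{Proposition}\label{pos}
There are continuous functions $x_j(t)=y_j(t)+O(1)$ with the following properties.
\begin{itemize}
\item[(a)] As $t\to\infty$, $m(x_j(t)+x,t+s)\to m_{c_j}(x-c_js)$ locally uniformly in $(x,s)$.
\item[(b)] $x_j(t)-x_j(s)=c_j(t-s)+o(1+|t-s|)$ as $s,t\to\infty$.
\item[(c)] If $t_n\to\infty$ and $|z_n-x_j(t_n)|\to\infty$ for every $j$, then $m(z_n+\cdot,t_n)\to1$ locally uniformly.
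\end{itemize}
\end{Proposition}
\begin{proof}
Part (c) follows from Lemma \ref{poles} and Proposition \ref{class}. By the same results, every limit of $m(y_j(t)+\cdot,t)$ has the form $m_{c_j}(\cdot-z)$. The set of these limits is closed and does not contain $1$. So $|z|\le C_j$ for all of them. Let $x_j(t)$ be a point where $m(\cdot,t)$ attains its maximum over $|x-y_j(t)|\le C_j$. Then (a) holds for $s=0$.

Since $m_x$ and $m_t$ are bounded in $L^2_x$, the function $m$ is uniformly continuous in $(x,t)$. Consider any locally uniform limit of $m(x_j(t)+x,t+s)$. Each of its time slices is a limit profile whose only possible pole is $\lambda_j$. So each slice satisfies $(u^\sigma\rho)_x=c_j\rho_x$. The first law in \eqref{cons} passes to the limit and becomes $\rho_s+c_j\rho_x=0$. This proves (a).

By Proposition \ref{loc}, $x_j(t+s)-x_j(t)$ is bounded for $0\le s\le1$. The function $m_{c_j}$ has a single maximum, so (a) forces $x_j(t+s)-x_j(t)\to c_js$, uniformly for such $s$. This gives (b). Finally we replace $x_j$ by its linear interpolation between integer times, which changes it by $o(1)$.
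\end{proof}

\section{Energy estimates outside the radiation zone}\label{s7}

Put
\[
E(x,t)=\int_x^\infty\mathfrak e(y,t)\,dy,\qquad H_j=H[m_{c_j}].
\]
For $\delta>0$, let $B_t$ be the set of $x$ where $|m-1|+|u-1|+|u_x|>\delta$ at time $t$.

\begin{lemma}\label{mono}
Let $v'\notin[5/8,4]$. There are $\delta,K,C>0$ with the following property. For a line $z(t)=z(0)+v't$, times $t_1<t_2$ and $r>0$, put
\[
\epsilon=Ce^{-r/K}+C\int_{t_1}^{t_2}e^{-\dist(z(t),B_t)/K}\,dt .
\]
Then
\begin{align*}
E(z(t_2)+r,t_2)&\le E(z(t_1)-r,t_1)+\epsilon&&\text{if }v'>4,\\
E(z(t_2)-r,t_2)&\ge E(z(t_1)+r,t_1)-\epsilon&&\text{if }v'<5/8 .
\end{align*}
\end{lemma}
\begin{proof}
Write $\nu=u-1$ and $\mu=m-1=\nu-\nu_{xx}$. The expressions $\mathfrak e$ and $\Gamma$ have no constant or linear terms. Their quadratic parts are
\[
\mathfrak e_2=\tfrac19(\sigma^2\mu^2+\mu_x^2),\qquad\Gamma_2=\tfrac13(\mu^2-2\mu\nu)+(\sigma-1)(\nu_x^2-\nu^2).
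\]
By Plancherel's theorem,
\[
\int(\mathfrak e_2-\Gamma_2)\,dx=\int\Bigl(1+\frac{3(1-s^2)}{(1+s^2)^2}\Bigr)\frac{\sigma^2+s^2}9|\hat\mu(s)|^2\,ds .
\]
The first factor is the group velocity, and it takes values in $[5/8,4]$. So for all $\nu\in H^3$,
\begin{equation}\label{quad}
\tfrac58\int\mathfrak e_2\le\int(\mathfrak e_2-\Gamma_2)\le4\int\mathfrak e_2,\qquad\int\mathfrak e_2\asymp\|\nu\|_{H^3}^2 .
\end{equation}

Let $\chi(x)=\frac12(1+\tanh(x/K))$ and $W=\chi'(x-z(t))^{1/2}$. By \eqref{cons},
\[
\frac d{dt}\int\chi(x-z(t))\,\mathfrak e\,dx=\int W^2\bigl((u^\sigma-v')\mathfrak e-\Gamma\bigr)\,dx .
\]
Replacing the bracket by its quadratic part costs at most $C\delta\|W\nu\|_{H^3}^2+C\sup_{B_t}W^2$. The first three derivatives of $W$ are $O(W/K)$. So moving $W$ inside the derivatives costs at most $CK^{-1}\|W\nu\|_{H^3}^2$. Now apply \eqref{quad} to $W\nu$, with $\delta$ small and $K$ large. The time derivative is at most $C\sup_{B_t}W^2$ if $v'>4$, and at least $-C\sup_{B_t}W^2$ if $v'<5/8$. We integrate in time and use
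\[
E(z+r,t)-Ce^{-r/K}\le\int\chi(x-z)\,\mathfrak e\,dx\le E(z-r,t)+Ce^{-r/K}.\qedhere
\]
\end{proof}

\begin{Proposition}\label{energy}
If $v>4$ is not one of the $c_j$, then
\[
\limsup_{t\to\infty}E(vt,t)\le\sum_{c_j>v}H_j .
\]
If $v<5/8$, then $\int_{-\infty}^{vt}\mathfrak e\,dx\to0$.
\end{Proposition}
\begin{proof}
Define
\[
E_j^\pm=\lim_{r\to\infty}\limsup_{t\to\infty}E(x_j(t)\pm r,t),\qquad E_0^-=0 .
\]

\emph{Crossing a soliton: $E_j^-\le E_j^++H_j$.} Along a characteristic $dx/dt=u^\sigma$, the law \eqref{cons} gives $dE/dt=-\Gamma$. For the exact soliton, characteristics move relative to the profile with velocity $u^\sigma-c_j=-(c_j-1)/\rho$, which is negative and bounded away from $0$. So the characteristic ending at distance $r$ to the left of the center was at distance $r+1$ to its right a fixed time earlier. Along this arc $-\int\Gamma\,dt$ is the increase of $E$, which is at most $H_j$.

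By \eqref{Gamma}, $\Gamma$ involves only $m$, $u$ and $u_x$. By Proposition \ref{pos}(a), the corresponding arc and integral for the actual solution converge to those for the soliton. The inequality follows.

\emph{Between solitons: $E_j^+\le E_{j-1}^-$.} Choose $v'\in(4,c_j)$, and let $z(s)$ be the line of slope $v'$ with $z(t)=x_j(t)+r$. For each fixed $s$ we have $z(s)\to+\infty$ as $t\to\infty$.

Let $j\ge2$, and let $t_1<t$ be the last time at which $z(t_1)=x_{j-1}(t_1)-r$. Then $t_1\to\infty$ as $t\to\infty$. By Proposition \ref{pos}(c), for large $s$ the part of $B_s$ to the right of $x_j(s)$ lies within a bounded distance of $\{x_1(s),\dots,x_j(s)\}$. By Proposition \ref{pos}(b), for $t_1\le s\le t$,
\[
\dist(z(s),B_s)\ge r-C+C^{-1}\min(t-s,\,s-t_1).
\]
Lemma \ref{mono} gives
\[
E(x_j(t)+2r,t)\le E(x_{j-1}(t_1)-2r,t_1)+Ce^{-r/K},
\]
and the inequality follows. For $j=1$, take for $t_1$ a fixed large time and use $E(z(t_1)-r,t_1)\to0$.

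By induction, $E_j^-\le H_1+\dots+H_j$. Now let $v>4$, and choose $v_1\in(4,v)$ such that no $c_j$ lies in $[v_1,v]$. Repeat the last argument with $v_1t$ in place of $x_j(t)$. The role of $x_{j-1}$ is taken by the slowest soliton faster than $v$, if there is one. This proves the first assertion.

For the second, choose $v'\in(v,5/8)$ and the line of slope $v'$ with $z(t)=vt+r$. By Proposition \ref{pos}(c), there is $t_1$ such that $B_s\subset(s,\infty)$ for $s\ge t_1$. As $t\to\infty$, we have $z(t_1)\to-\infty$, and the integral in $\epsilon$ tends to $0$. Lemma \ref{mono} gives $\liminf E(vt,t)\ge H[m_0]-Ce^{-r/K}$ for every $r$.
\end{proof}

\section{Soliton resolution for the DP and Novikov equations}\label{s8}

We can now state and prove the main result. Recall that $u_c$ and $m_c=u_c-u_c''$ are the soliton profiles of Lemma \ref{sol}.

\begin{theorem}\label{main}
Let $\sigma\in\{1,2\}$, let $m_0>0$ with $m_0-1\in H^1(\R)$, and let $m$ be the global solution of \eqref{eq}. The zeros of the scattering coefficient \eqref{aPi} of $m_0$ are simple and lie in $(-\lambda_0,0)$. Denote them by $\lambda_1>\lambda_2>\cdots$, let $\mathcal N\in\{0,1,\dots,\infty\}$ be their number, and put
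\[
c_j=1+\frac1{k(-\lambda_j)^2-1}.
\]
Then $c_1>c_2>\dots>4$ and $\sum_jH[m_{c_j}]\le H[m_0]$. There are continuous functions $x_j(t)=c_jt+O(t^{1/2})$ and an integer-valued function $n(t)\to\mathcal N$ such that the following hold as $t\to\infty$.

1. On the whole line,
\begin{equation}\label{res1}
\Bigl\|m(\cdot,t)-1-\sum_{j\le n(t)}\bigl(m_{c_j}(\cdot-x_j(t))-1\bigr)\Bigr\|_{L^\infty(\R)}\to0 .
\end{equation}

2. If $v>4$ is not one of the $c_j$, then
\begin{equation}\label{res2}
\Bigl\|m(\cdot,t)-1-\sum_{c_j>v}\bigl(m_{c_j}(\cdot-x_j(t))-1\bigr)\Bigr\|_{H^1(x>vt)}\to0 .
\end{equation}

3. If $v<5/8$, then $\|m(\cdot,t)-1\|_{H^1(x<vt)}\to0$.

The same statements hold for $u$, with $u_{c_j}$, $W^{2,\infty}$ and $H^3$ in place of $m_{c_j}$, $L^\infty$ and $H^1$.
\end{theorem}
\begin{proof}
The assertion on the zeros is Corollary \ref{zeros}. Take the functions $x_j$ of Proposition \ref{pos}. For fixed $r$, any finite number of the windows $|x-x_j(t)|\le r$ are eventually disjoint. On each window, $m$ converges uniformly and $m_x$ converges weakly in $L^2$. Hence
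\begin{equation}\label{lsc}
\liminf_{t\to\infty}\int_{|x-x_j(t)|\le r}\mathfrak e\,dx\ge\int_{-r}^r\mathfrak e[m_{c_j}]\,dx .
\end{equation}
This gives $\sum_jH_j\le H[m_0]$. Put $\epsilon_n=\sup_{j>n}\|m_{c_j}-1\|_{L^\infty}$, with $\epsilon_n=0$ if $n=\mathcal N$. If $\mathcal N=\infty$, then $H_j\to0$, and \eqref{coer} gives $\epsilon_n\to0$.

Fix a finite $n\le\mathcal N$. We claim that the norm in \eqref{res1}, with $n(t)$ replaced by $n$, has upper limit at most $\epsilon_n$. Evaluate the function inside the norm along any sequence $(z_l,t_l)$ with $t_l\to\infty$. After passing to a subsequence, there are two cases.
\begin{itemize}
\item We have $|z_l-x_j(t_l)|\to\infty$ for every $j$. Then the function tends to $0$, by Proposition \ref{pos}(c).
\item We have $z_l-x_j(t_l)\to z$ for one $j$. By Proposition \ref{pos}(a), the function tends to $0$ if $j\le n$, and to $m_{c_j}(z)-1$ if $j>n$.
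\end{itemize}
This proves the claim. If $\mathcal N<\infty$, we obtain \eqref{res1} with $n(t)=\mathcal N$. Otherwise we obtain it by letting $n(t)\to\infty$ slowly enough.

For \eqref{res2}, compare \eqref{lsc} with Proposition \ref{energy}; only finitely many $c_j$ exceed $v$. The energy in $x>vt$ outside the corresponding windows has an upper limit that tends to $0$ as $r\to\infty$. Lower semicontinuity holds on every subinterval of a window, so the energy in each fixed window converges to the right side of \eqref{lsc}. Since $m$ converges uniformly there, the weak convergence of $m_x$ is strong. As $\mathfrak e\asymp(m-1)^2+m_x^2$, we get \eqref{res2}. Part 3 is the second assertion of Proposition \ref{energy}.

The statements for $u$ follow by convolution with $\frac12e^{-|x|}$, using parts 2 and 3 for a slightly smaller and a slightly larger $v$ respectively.
\end{proof}

In particular, $m(\cdot,t)\to1$ uniformly if and only if $a$ has no zeros. The behavior as $t\to-\infty$ follows from the symmetry $(x,t)\mapsto(-x,-t)$. We conclude with asymptotic stability.

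\begin{corollary}
Let $m_*\in\M$ be a datum whose solution resolves into finitely many solitons, with speeds $c_1^*>\dots>c_n^*$. For example, $m_*$ may be the initial value of a smooth soliton or $n$-soliton. For every sufficiently small $\varepsilon>0$ there is $\delta>0$ with the following property. If $\|m_0-m_*\|_{H^1}<\delta$, then there are speeds $c_j$ with $|c_j-c_j^*|<\varepsilon$, and positions $x_j(t)=c_jt+O(t^{1/2})$, such that
\[
\Bigl\|u(\cdot,t)-1-\sum_{j=1}^n\bigl(u_{c_j}(\cdot-x_j(t))-1\bigr)\Bigr\|_{H^3(x>(4+\varepsilon)t)}\to0,\qquad t\to\infty .
\]
\end{corollary}
\begin{proof}
By Theorem \ref{main}, the scattering coefficient of $m_*$ has exactly $n$ zeros, and they correspond to the speeds $c_j^*$. By Proposition \ref{jost}, $a$ depends continuously on the potential, locally uniformly in $\D$. The zeros with speed at least $4+\varepsilon$ lie in a fixed compact subinterval of $(-\lambda_0,0]$. By Hurwitz's theorem, for small $\delta$ there are exactly $n$ of them, and they are close to those of $m_*$. Part 2 of Theorem \ref{main}, with $v=4+\varepsilon$, gives the result.
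\end{proof}

\end{document}
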